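\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\Win}{\mathrm{Win}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
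\newcommand{\qed}{\nolinebreak\hspace{\stretch{1}}$\Box$}

\begin{document}

\title{Pointwise convergence of multiple ergodic averages for commuting transformations and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parindent 0pt

\begin{abstract}
For any commuting probability-preserving transformations $T_1,\ldots,T_k$ of $(X,\mu)$ and any $f_1,\ldots,f_k\in L^\infty(\mu)$, the averages
\[\frac1N\sum_{n=1}^N(f_1\circ T_1^n)(f_2\circ T_2^n)\cdots(f_k\circ T_k^n)\]
converge almost everywhere. This is the pointwise form of Tao's norm convergence theorem. The same holds for commuting actions of $\bbZ^m$ or $\bbR^m$. In discrete time we also bound the tail of the number of $\eps$-fluctuations by a power law, uniformly over all systems. The proof is finitary. Its main step shows that one variable can be eliminated from a multiple average, at all scales at once, using a bounded number of test functions. This is proved by showing that any bound on that number implies an exponentially better one.
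\end{abstract}

\parskip 7pt

\section{Introduction}

Let $T_1,\ldots,T_k$ be commuting invertible probability-preserving transformations of $(X,\mu)$. The averages
\[\frac1N\sum_{n=1}^N(f_1\circ T_1^n)(f_2\circ T_2^n)\cdots(f_k\circ T_k^n)\]
entered ergodic theory with the proofs of Szemer\'edi's theorem and its multidimensional version by Furstenberg~\cite{Fur} and by Furstenberg and Katznelson~\cite{FK}. Their convergence in $L^2(\mu)$ is well understood. It was proved for powers of one transformation by Host and Kra~\cite{HK} and by Ziegler~\cite{Zie}, and in general by Tao~\cite{Tao}. Austin~\cite{Aus} then treated polynomial averages in continuous time, and Walsh~\cite{Wal} treated polynomial averages for discrete nilpotent groups.

The Furstenberg--Bergelson--Leibman conjecture~\cite[Section 5.5]{BL} predicts that such averages also converge almost everywhere; see~\cite{Mir} for a recent survey. We prove this for the averages above, for every $k$ and with no assumption on the system. Write $[N]=\{1,\ldots,N\}$.

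\begin{thm}\label{thm:main}
Let $T_1,\ldots,T_k:\bbZ^m\curvearrowright(X,\mu)$ be pairwise commuting probability-preserving actions. For any $f_1,\ldots,f_k\in L^\infty(\mu)$ the averages
\[A_N:=\frac1{N^m}\sum_{n\in[N]^m}\ \prod_{i=1}^kf_i\circ T_i^n\]
converge $\mu$-almost everywhere as $N\to\infty$.
\end{thm}

The choice $m=1$, $T_i=T^i$ gives Furstenberg's averages along arithmetic progressions. Theorem~\ref{thm:main} follows at once from a uniform estimate. Say that a sequence $(a_N)$ \textbf{has $n$ $\eps$-fluctuations} if there are $N_1<N_1'\le N_2<N_2'\le\cdots\le N_n<N_n'$ with $|a_{N_j}-a_{N_j'}|\ge\eps$ for every $j$.

\begin{thm}\label{thm:fluct}
For every $k$, $m$ and $\eps>0$ there are $C,c>0$ such that, for all actions as above and all measurable $f_i:X\to[-1,1]$,
\[\mu\big\{\omega:\ (A_N(\omega))_{N\ge1}\hbox{ has $n$ $\eps$-fluctuations}\big\}\le Cn^{-c}\qquad\hbox{for all }n\ge1.\]
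\end{thm}

In continuous time we obtain the following.

\begin{thm}\label{thm:flow}
Let $\tau:\bbR^D\curvearrowright(X,\mu)$ be a jointly measurable probability-preserving action. Let $q:\bbR^r\to\bbR^m$ be a polynomial map of degree $e\ge1$ whose homogeneous part of degree $e$ has derivative of rank $m$ at some point, and let $L_1,\ldots,L_k:\bbR^m\to\bbR^D$ be linear. For any $f_1,\ldots,f_k\in L^\infty(\mu)$ the averages
\[\frac1{\lambda^r}\int_{[0,\lambda]^r}\ \prod_{i=1}^kf_i\circ\tau^{L_iq(t)}\,\mathrm{d}t\]
converge almost everywhere as $\lambda\to\infty$.
\end{thm}

In particular, the convergence in Austin's theorem~\cite{Aus} holds almost everywhere when the polynomial maps have the form $q(t)\mathbf{v}_i$ for one real polynomial $q$ and arbitrary vectors $\mathbf{v}_i$. We do not treat general tuples of polynomials.

Proofs of norm convergence replace one of the functions by a combination of products of simpler functions, and so reduce $k$. For pointwise convergence this has to be done at all scales simultaneously, with a supply of simpler functions whose size does not depend on the number of scales. We prove that this is possible by a bootstrap. Suppose that a supply of size $2^K$ suffices. Then each function can be modelled by a few members of the supply, and hence by labels of about $K$ bits. A sampling argument shows that for such labelled functions a supply of size polynomial in $K$ suffices. Iterating this removes all dependence on the number of scales.

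Section~\ref{sec:fin} formulates the finitary statement and deduces the three theorems from it. Section~\ref{sec:labels} contains the sampling argument, and Section~\ref{sec:ind} the bootstrap. Apart from elementary facts about martingales, the only result we quote is Finner's generalization of H\"older's inequality~\cite{Fin}.

Let us first describe the closest earlier work. Bourgain~\cite{Bou90} proved pointwise convergence for two powers of one transformation. Longer averages have been treated under structural assumptions: see Derrien and Lesigne~\cite{DL}, Assani~\cite{Ass} and Huang, Shao and Ye~\cite{HSY} for powers of one transformation, and Donoso and Sun~\cite{DS} for distal systems of commuting transformations. Recent preprints of OpenAI~\cite{O1,O2} treat $T_i=T^i$ for every $k$ when $T$ is mixing, and three powers of an arbitrary transformation. They rest on estimates for the trilinear Hilbert transform. For polynomial iterates of distinct degrees, pointwise convergence is due to Krause, Mirek and Tao~\cite{KMT} in a bilinear case and to Kosz, Mirek, Peluse, Wan and Wright~\cite{KMPWW} in general. Results in continuous time include~\cite{CDKR,HSX}. For arbitrary commuting transformations, norm convergence has been quantified by variation estimates~\cite{DKST,DST,vD}, but estimates of that kind do not imply pointwise convergence. None of these results is used below.

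Several of our devices are borrowed. The coordinates in which the $i$th function omits the $i$th variable are those of~\cite{Tao}. Modelling one function by tests built from the others is central to~\cite{Wal}, and we construct the models by the energy increment of weak regularity~\cite{FrK}. The aim of losing only a logarithm of the number of structured pieces goes back to Bourgain's multi-frequency inequality~\cite{Bou89}. Section~\ref{sec:labels} uses leave-one-out arguments of the kind familiar from Clarkson's work~\cite{Cla}, and a shrinking procedure in the spirit of the halving algorithm~\cite{Lit} and of hypergraph containers~\cite{BMS,ST}.

\section{Formulating a finitary question}\label{sec:fin}

Fix $k$ and $m$, and put $V=[k]$ and $R=16km$. Constants implied by $O(\cdot)$ depend only on $k$ and $m$. Throughout, $0<\eps\le1/2$ and $K\ge2$ is an integer.

A function of $\eps$ is \textbf{tame} if it is at most the $h$-fold iterated exponential $\exp^{(h)}(1/\eps)$ for some $h=h(k,m)$. The letter $C$ denotes tame quantities, which may change from line to line. Sums, products and exponentials of tame quantities are tame, and so is a tame function evaluated at $1/C$.

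Many statements below give a bound $K^C$ outside an event of probability $1/K$. On replacing $K$ by a power, they give a bound of the same form outside an event of probability $K^{-C'}$, for any prescribed tame $C'$. We use this without comment when taking union bounds.

\subsection{Lists and windows}

Fix an integer $L\ge0$. \emph{No constant will depend on $L$ unless we say so.} Let $x=(x_v)_{v\in V}$ have independent coordinates, each uniform on $\{0,\ldots,2^L-1\}^m$. Probabilities refer to $x$ unless otherwise stated. We abbreviate $S\sm\{v\}$ to $S\sm v$.

For a \textbf{time} $t\in\{0,\ldots,L\}$, let $Q_t(x_v)$ be the dyadic cube of side $2^{L-t}$ that contains $x_v$, and let $Q_t(x)=\prod_vQ_t(x_v)$. For $S\subseteq V$, let $\cG_t^S$ be the $\sigma$-algebra generated by $x_S=(x_v)_{v\in S}$ and $Q_t(x)$. All filtrations and processes are constant after time $L$. Given $\cG_t^S$, the coordinates outside $S$ are independent and uniform on their cubes. In particular,
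\begin{equation}\label{eq:indep}
\sfP(E\,|\,\cG_t^{V\sm z})=\sfP(E\,|\,\cG_t^{S\sm z})\qquad\hbox{if }z\in S\hbox{ and }E\in\cG_t^S.
\end{equation}
Each atom of $\cG_t^S$ splits into at most $2^{km}$ equal atoms of $\cG_{t+1}^S$. Hence if $\sfP(E_t\,|\,\cG_t^S)\le\beta$ for all $t$, and $\Theta$ is a random set of times with $\{t\in\Theta\}\in\cG^S_{t+1}$, then
\begin{equation}\label{eq:check}
\sfP(E_t\hbox{ occurs for some }t\in\Theta)\le2^{km}\beta\,\sfE|\Theta|.
\end{equation}

\begin{dfn}[Lists]
An \textbf{$S$-list} $\cU$ is a sequence of finite sets $\cU_0(x)\subseteq\cdots\subseteq\cU_L(x)$ such that $\cU_t$ is $\cG_t^S$-measurable. Its \textbf{size} is $\max_x|\cU_L(x)|$. An entry \textbf{arrives} at the first time it belongs to the list.
\end{dfn}

We number the entries in order of arrival, breaking ties by a fixed ordering. Thus we can speak of the entry in a given position, and can truncate a list at a given size. Unions, Cartesian products and images of $S$-lists are $S$-lists. An $S$-list is also an $S'$-list for every $S'\supseteq S$.

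By a \textbf{function} we now mean a map $\phi:\bbZ^m\times\{0,1\}^{\mathbb N}\to[-1,1]$ that depends on only finitely many bits of its second argument. These bits are independent and unbiased, and will serve as a source of noise. Maps from the same domain into finite alphabets are subject to the same finiteness condition. For finite $W\subset\bbZ^m$, write $\av{\phi}_W$ for the mean of $\phi$ over $W\times\{0,1\}^{\mathbb N}$.

\begin{dfn}[Windows; scores]
A cube $W=y+[N]^m$ is \textbf{$z$-admissible} at $(x,t)$ if
\[N\ge2^{L-t}/R\qquad\hbox{and}\qquad W\subseteq Q_t(x_z)+\sum_{v\ne z}x_v.\]
It is \textbf{admissible} if it is $z$-admissible for every $z\in V$. The \textbf{score} of a list $\cF$ of functions is
\[Y_{t,W}=\max_{\phi\in\cF_t}|\av{\phi}_W|.\]
A \textbf{$z$-score} is the score of a $(V\sm z)$-list. An empty maximum is $0$.
\end{dfn}

The following lemma is our only input about averaging over cubes. It is essential that its bound does not involve the size of the list.

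\begin{lem}\label{lem:stable}
Let $Y$ be the score of a $(V\sm z)$-list $\cF$. There are a random set of times $\cT$ with $\{t\in\cT\}\in\cG_t^{V\sm z}$, and a $(V\sm z)$-list $\cF'\subseteq\cF$ with score $Y'$, such that:
\begin{itemize}
\item[(a)] $\sfP(|\cT|+|\cF'_L|>C_1n)\le e^{-n}$ for all $n\ge1$, where $C_1=C_1(\eps)\ge1$ is tame;
\item[(b)] $Y_{t,W}\le Y'_{t,W}+\eps$ whenever $W$ is $z$-admissible at time $t$;
\item[(c)] $|Y_{t,W}-Y_{t',W'}|\le\eps$ whenever $t\le t'$, $[t,t']\cap\cT=\emptyset$, and $W,W'$ are $z$-admissible at times $t,t'$ respectively.
\end{itemize}
\end{lem}

\textbf{Proof}\quad Fix $x_{V\sm z}$, and translate the functions so that the windows become subsets of $Q_t:=Q_t(x_z)$. Adding the zero function to $\cF_0$ changes no score. The process $\Phi_t=\max_{\phi\in\cF_t}|\av{\phi}_{Q_t}|$ is a submartingale with values in $[0,1]$. Let $h$ be minimal with $4mR2^{-h}\le\eps/4$, and call the dyadic subcubes of $Q_t$ of generation $\min(t+h,L)$ its \emph{cells}. The mean of a function over a $z$-admissible window is within $\eps/4$ of its mean over the union of the cells inside that window.

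Put $t_0=0$. Given $t_j$, choose $\phi_j\in\cF_{t_j}$ attaining $\Phi_{t_j}$. Let $t_{j+1}$ be the first later time $t$ at which some $z$-admissible $W$ satisfies
\[Y_{t,W}>\Phi_{t_j}+\eps/2\qquad\hbox{or}\qquad|\av{\phi_j}_W|<\Phi_{t_j}-\eps/2,\]
with $t_{j+1}=\infty$ if there is none. Let $\cT$ be the set of finite $t_j$. Then (c) is immediate.

At time $t_j$, put $\phi_j$ into $\cF'$. Also put in at most $(5/\eps)^{2^{mh}}$ members of $\cF_{t_j}$ whose vectors of means over the cells are $(\eps/2)$-dense, in the maximum norm, among those of all members. These give (b) at the times in $\cT$, and $\phi_j$ gives it at the other times.

For (a), put $M_t=\av{\phi_j}_{Q_t}$ for $t\ge t_j$, and $u=t_{j+1}+h$. Then $M$ is a martingale, $|M_t|\le\Phi_t$ and $|M_{t_j}|=\Phi_{t_j}$. If $t_{j+1}<\infty$, then on some cell of $Q_{t_{j+1}}$ we have $\Phi_u>\Phi_{t_j}+\eps/4$ or $|M_u|<\Phi_{t_j}-\eps/4$. On that cell, one of $\Phi_u-|M_u|$ and $|M_u-M_{t_j}|$ exceeds $\eps/8$. So, conditionally on the past at time $t_j$,
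\[\sfE(\Phi_u^2-\Phi_{t_j}^2)\ge\sfE(\Phi_u-|M_u|)^2+\sfE(M_u-M_{t_j})^2\ge2^{-mh}(\eps/8)^2\,\sfP(t_{j+1}<\infty).\]
Since $u\le t_{j+h+1}$ and $\Phi^2$ is a submartingale, the left sides have expected sum at most $h+1$. Hence, given the past at any $t_j$, the expected number of later elements of $\cT$ is at most some tame integer $C$. Repeated use of Markov's inequality gives $\sfP(|\cT|>1+3Cn)\le3^{-n}$ for integers $n\ge1$, and (a) follows. \qed

\subsection{The elimination theorem}

Here is the finitary result behind Theorem~\ref{thm:fluct}.

\begin{thm}\label{thm:elim}
Let $z\in A\subseteq U\subseteq V$. For each $i\in A$ let $\cF_i$ be a $(U\sm i)$-list of functions of size at most $K$. Then there are $(U\sm\{i,z\})$-lists $\cF_i'$ of functions, for $i\in A\sm z$, of size at most $K^C$, such that the following holds with probability at least $1-1/K$. For every $t$, every admissible $W$ and every $\phi_z\in\cF_{z,t}$,
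\[\max_{\phi_i\in\cF_{i,t}}\Big|\Big\langle\phi_z\prod_{i\in A\sm z}\phi_i\Big\rangle_W\Big|\le\max_{\psi_i\in\cF'_{i,t}}\Big|\Big\langle\phi_z\prod_{i\in A\sm z}\psi_i\Big\rangle_W\Big|+\eps.\]
\end{thm}

The right side no longer involves $x_z$, except through its cube. In the rest of this section we assume Theorem~\ref{thm:elim} and deduce the results of the introduction.

\begin{prop}\label{prop:few}
Let $\emptyset\ne A\subseteq V$, and for $i\in A$ let $\cF_i$ be a $(V\sm i)$-list of functions of size at most $K$. With probability at least $1-1/K$ there is a set $\cT(x)$ of at most $K^C$ times such that
\[\Big|\Big\langle\prod_{i\in A}\phi_i\Big\rangle_W-\Big\langle\prod_{i\in A}\phi_i\Big\rangle_{W'}\Big|\le\eps\]
whenever $t\le t'$, $[t,t']\cap\cT(x)=\emptyset$, $\phi_i\in\cF_{i,t}$, and $W,W'$ are admissible at times $t,t'$.
\end{prop}

\textbf{Proof}\quad We induct on $|A|$. It suffices to obtain an error $O(\eps)$. If $|A|=1$, apply Lemma~\ref{lem:stable} to $(1+\phi)/2$, for the entry $\phi$ in each position of the list.

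Otherwise choose $z\in A$, and put $n_0=\lceil\eps^{-2}\rceil$ and $\cR^0=\cF_z$. Let $n\le n_0$, and suppose that $\cR^n$ is a $(V\sm z)$-list whose entries are bounded by $1+n$. Apply Theorem~\ref{thm:elim} with $U=V$, with error $\eps/(1+n)$, and with $\cR^n/(1+n)$ in place of $\cF_z$. Call the resulting lists $\cH_i^n$. Let $\cR^{n+1}$ consist of all $g\pm\eps\prod_i\psi_i$ with $g\in\cR^n$ and $\psi_i\in\cH_i^n$. All these lists have size at most $K^C$.

For the entry $g$ in a given position of $\cR^n$, the quantity
\[Y^n_{t,W}(g)=\max_{\psi_i\in\cH^n_{i,t}}\Big|\Big\langle g\prod_i\psi_i\Big\rangle_W\Big|\]
is $1+n$ times a $z$-score. Put into $\cT$ the times given by Lemma~\ref{lem:stable} for all these scores, with error $\eps/(1+n)$. For each $n$, also put in the times given by the inductive hypothesis, with error $\eps^2$, for the lists $\{\phi\psi:\phi\in\cF_i,\ \psi\in\cH_i^n\}$, $i\in A\sm z$.

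Now take $t,t',W,W'$ and $\phi_i$ as in the statement. Start from $g=\phi_z\in\cR^0_t$. If $g\in\cR^n_t$ and $Y^n_{t,W}(g)>\eps$, then passing to a suitable $g\pm\eps\prod_i\psi_i\in\cR^{n+1}_t$ reduces $\av{g^2}_W$ by more than $\eps^2$. So for some $n\le n_0$ we reach $g\in\cR_t^n$ with $Y^n_{t,W}(g)\le\eps$, and then $Y^n_{t',W'}(g)\le2\eps$. The means of $g\prod_{i\ne z}\phi_i$ over $W$ and $W'$ are therefore at most $2\eps$ and $3\eps$ in modulus. The difference $\phi_z-g$ is a sum of at most $n_0$ terms $\pm\eps\prod_i\psi_i$, and the contribution of each changes by at most $\eps^3$ between $W$ and $W'$. The total change is at most $7\eps$. \qed

\textbf{Proof of Theorems~\ref{thm:fluct} and~\ref{thm:main} from Theorem~\ref{thm:elim}}\quad We use transference in the manner of Calder\'on~\cite{Cal}. Write $T^x=\prod_iT_i^{x_i}$ and $s(x)=\sum_ix_i$. For $\omega\in X$ define
\[\phi_i^x(y)=f_i\big(T_i^{\,y-s(x)}T^x\omega\big).\]
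This does not depend on $x_i$, so it defines a $(V\sm i)$-list with a single entry, which arrives at time $0$. Moreover,
\[A_N(T^x\omega)=\Big\langle\prod_i\phi_i^x\Big\rangle_{s(x)+[N]^m}.\]

Let $E$ be the set of points of $X$ at which the averages have $n$ $\eps$-fluctuations with all lengths at most $N_*$. Choose $L$ with $2^L\ge RN_*$. For $N\le N_*$ define $t(N)$ by $RN/2<2^{L-t(N)}\le RN$. The window $s(x)+[N]^m$ is admissible at time $t(N)$ outside an event of probability $2km/R=1/8$.

Choose $\omega$ with law $\mu$, independently of $x$. Then $T^x\omega$ has law $\mu$ and is independent of $x$. Condition on $T^x\omega$, suppose that it lies in $E$, and fix pairs $(N_j,N_j')$ witnessing this. By Markov's inequality, with probability at least $1/2$ both windows are admissible for at least $n/2$ of the pairs.

For each $\omega$, apply Proposition~\ref{prop:few} with error $\eps/2$. Outside an event of probability $1/K$, each such pair has $[t(N_j'),t(N_j)]\cap\cT(x)\ne\emptyset$. Since $|A_N-A_{N'}|\le2m(1-N/N')$ for $N<N'$, we have $N_j'\ge(1+\eps/2m)N_j$. So any one time belongs to $O(1/\eps)$ of these intervals, and $n\le O(K^C/\eps)$.

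For larger $n$ it follows that $\mu(E)/2\le1/K$. Taking $K$ comparable to a small power of $n$ and letting $N_*\to\infty$ proves Theorem~\ref{thm:fluct}. Hence, almost everywhere, the number of $\eps$-fluctuations is finite for every rational $\eps>0$. Theorem~\ref{thm:main} follows by multilinearity. \qed

\textbf{Proof of Theorem~\ref{thm:flow}}\quad The passage to continuous time is standard; compare~\cite{BLM} and the time changes in~\cite{Aus}. Put $\Phi_\omega(y)=\prod_if_i(\tau^{L_iy}\omega)$. Let $\Delta$ be an invertible rational diagonal matrix. For each $u\in[0,1)^m$, apply Theorem~\ref{thm:main} to the actions $n\mapsto\tau^{L_i\Delta n}$ and the functions $f_i\circ\tau^{L_i\Delta u}$. Fubini's theorem and bounded convergence show that, for almost every $\omega$, the integral
\[\int\Phi_\omega(\lambda y)g(y)\,\mathrm{d}y\]
converges as $\lambda\to\infty$ when $g$ is the indicator of $\Delta[0,1]^m$. These countably many indicators span a dense subspace of $L^1(\bbR^m)$. So for almost every $\omega$ the integral converges for all $g\in L^1(\bbR^m)$.

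The average in the theorem equals $\int\Phi_\omega(\lambda^ey)\,\mathrm{d}\nu_\lambda(y)$, where $\nu_\lambda$ is the image of Lebesgue measure on $[0,1]^r$ under $t\mapsto\lambda^{-e}q(\lambda t)$. These maps converge in $C^1$ to the leading part of $q$, which is a submersion off a closed null set. By the change-of-variables formula, $\nu_\lambda$ converges in total variation to an absolutely continuous measure. The result follows. \qed

\section{Eliminating a variable from labels}\label{sec:labels}

We first prove a version of Theorem~\ref{thm:elim} in which $x_z$ serves only to select entries from a larger list that does not involve it.

\begin{dfn}[Kinds; complexity]
Let $S\subseteq T\subseteq V$. A list of \textbf{kind} $(S,T)$ is a $T$-list which is contained, for every $x$ and $t$, in a specified $S$-list, called its \textbf{catalogue}. It has \textbf{complexity at most $K$} if its size is at most $K$ and its catalogue has size at most $2^K$.
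\end{dfn}

\begin{prop}\label{prop:labels}
Let $\cU_1,\ldots,\cU_q$ be lists of kinds $(S_j,T_j)$ and complexity at most $K$, where $q=O(1)$. Let $z\in V$ lie in none of the $S_j$. For each tuple $u$ of possible entries, let $Y(u)$ be a $z$-score. Then there are lists $\cU_j'$ of kinds $(S_j,T_j\sm z)$, with the same catalogues and of size at most $K^C$, such that with probability at least $1-1/K$,
\[\max_{u\in\prod_j\cU_{j,t}}Y_{t,W}(u)\le\max_{u\in\prod_j\cU'_{j,t}}Y_{t,W}(u)+\eps\]
for every $t$ and every $z$-admissible $W$.
\end{prop}

Throughout this section, windows are understood to be $z$-admissible.

We begin with some reductions. Lists with $z\notin T_j$ can be left unchanged, and the maximum over them absorbed into the score. In the other lists, replace each entry by its position in the catalogue. A tuple of positions is assigned the list of functions belonging to the corresponding entries, once these have all arrived in their catalogues. This still defines a $z$-score, because $z\notin S_j$. Finally, combine lists that have the same $T_j$, and add trivial lists where needed. After enlarging $K$, it is enough to prove the following.

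\begin{itemize}
\item[($*$)] \emph{Let $\cS$ be a family of subsets of $V$, all containing $z$, such that $z\in T\subseteq S\in\cS$ implies $T\in\cS$. For $S\in\cS$, let $A_S$ be a set of at most $2^K$ \textbf{labels}, and let $\cC_S$ be an $S$-list of size at most $K$ with entries in $A_S$. Let $Y(c)$ be a $z$-score for each $c\in\prod_SA_S$. Then there are $(S\sm z)$-lists $\cP_S$ of size at most $K^C$, with entries in $A_S$, such that with probability at least $1-1/K$, for all $t$ and $W$,}
\[\max_{c\in\prod_S\cC_{S,t}}Y_{t,W}(c)\le\max_{c\in\prod_S\cP_{S,t}}Y_{t,W}(c)+\eps.\]
\end{itemize}

We prove ($*$) by induction on $|\cS|$, the empty case being trivial. We may treat each choice of positions in the lists $\cC_S$ separately and take unions. So assume that $\cC_S$ has at most one entry, $c_S=c_S(x)$. Write $c=(c_S)_{S\in\cS}$ and $c_{-S}=(c_T)_{T\ne S}$. Let $\theta$ be the first time by which all these entries have arrived, or $\infty$ if there is none. Put
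\[\alpha=2^{-K|\cS|}/(C_1K),\]
where $C_1$ comes from Lemma~\ref{lem:stable}. Note that $\log(1/\alpha)\le K^C$.

\subsection{Removing one label}

The inductive step trades a label on a maximal set for further labels on smaller sets.

\begin{lem}\label{lem:step}
For each maximal $S\in\cS$ one can choose
\begin{itemize}
\item for each $T\in\cS$ with $T\subsetneq S$, a $T$-list $\cW_{S,T}$ of size at most $K^C$, with entries in a set of at most $2^{K^C}$ auxiliary labels, and
\item for each tuple $w=(w_T)_T$ of auxiliary labels, an $(S\sm z)$-list $\cE_S(w)$ of size at most $K^C$, with entries in $A_S$,
\end{itemize}
together with events $Z_t$ satisfying $\sfP(Z_t\,|\,\cG_t^{V\sm z})\le2^m\alpha$, so that the following holds with probability $1-O(1/K)$. Whenever $t\ge\theta$ and $x\notin Z_t$, there are a maximal $S$ and a tuple $w\in\prod_T\cW_{S,T,t}$ such that
\begin{equation}\label{eq:step}
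Y_{t,W}(c)\le\max_{a\in\cE_{S,t}(w)}Y_{t,W}(a,c_{-S})+\eps\qquad\hbox{for all }W.
\end{equation}
\end{lem}

\textbf{Proof of ($*$) from Lemma~\ref{lem:step}}\quad For fixed values of $c_{-S}$ and $w$, the maximum in~(\ref{eq:step}) is a $z$-score. For each maximal $S$, apply the inductive hypothesis to these scores and to the family $\cS\sm\{S\}$, pairing the auxiliary labels with the original ones.

Put the original components of the resulting labels into the lists $\cP_T$. Put into $\cP_S$ all the lists $\cE_S(w)$ for which $w$ is formed from their auxiliary components. Those components come from $(T\sm z)$-lists with $T\subset S$, so $\cP_S$ is an $(S\sm z)$-list. All the sizes are at most $K^C$. Let $Y^*_{t,W}$ be the maximum of $Y_{t,W}(\cdot)$ over $\prod_S\cP_{S,t}$; this is a $z$-score. With probability $1-O(1/K)$,
\begin{equation}\label{eq:offZ}
Y_{t,W}(c)\le Y^*_{t,W}+2\eps\qquad\hbox{whenever }t\ge\theta\hbox{ and }x\notin Z_t.
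\end{equation}

It remains to remove the events $Z_t$. Let $\cT$ be the union of the sets given by Lemma~\ref{lem:stable} for $Y^*$ and for all the scores $Y(c')$, $c'\in\prod_SA_S$. Let
\[\Theta=\{t:\ t\in\cT\hbox{ or }t+1\in\cT\}\cup\{L\}.\]
Then $\sfE|\Theta|=O(C_12^{K|\cS|})$. By~(\ref{eq:check}) and the choice of $\alpha$, with probability $1-O(1/K)$ no $Z_t$ with $t\in\Theta$ occurs. So~(\ref{eq:offZ}) applies at every $t\in\Theta$ with $t\ge\theta$.

If $t\ge\theta$ is not in $\Theta$, let $t'$ be the next element of $\Theta$, and let $W'$ be any window at time $t'$. Then $[t,t']\cap\cT=\emptyset$, and so
\[Y_{t,W}(c)\le Y_{t',W'}(c)+\eps\le Y^*_{t',W'}+3\eps\le Y^*_{t,W}+4\eps.\]
Adjusting $\eps$ and $K$ gives ($*$). \qed

The proof of Lemma~\ref{lem:step} splits into two cases. Both use the following consequence of Lemma~\ref{lem:stable}.

Let $\cD$ be an $(S\sm z)$-list of size at most $n$. For $\Pi\subseteq[n]$, let $\cD^\Pi$ be the sublist of entries whose positions lie in $\Pi$. Suppose we have a $z$-score $Y(a,b)$ for each possible entry $a$ and each value of a parameter $b$. Say that $a$ \textbf{wins against $\Pi$} for $b$ at time $t$ if $a\in\cD_t$ and
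\[Y_{t,W}(a,b)>\max_{a'\in\cD^\Pi_t}Y_{t,W}(a',b)+\eps\qquad\hbox{for some }W.\]

\begin{lem}\label{lem:sample}
Let $H\ge2$ be an integer, and suppose that $b$ takes at most $e^H$ values. There is a set $\Pi$ with $|\Pi|\le CH^3$ such that, with probability at least $1-e^{-H}$, for each $b$ at most $n/H$ entries ever win against $\Pi$.
\end{lem}

\textbf{Proof}\quad Fix $b$, and put $J=4C_1H$ and $N=\lceil4HJ\rceil$. Given a sequence of $N+1$ positions, call one of its terms a \emph{leader} if its entry wins against the other $N$ terms at some time.

Consider the lists of functions that define the scores of these entries, each counted from the arrival of the entry. Apply Lemma~\ref{lem:stable} to their union. By part (b), when a leader wins, some member of $\cF'$ belongs to that leader's list and to none of the others. Lists only grow, so one function cannot do this for two different leaders. By part (a), the probability that there are more than $J$ leaders is at most $e^{-4H}$.

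Now choose the positions independently and uniformly from $[n]$. By Markov's inequality, for all $x$ outside a set of measure $4He^{-4H}$, the chance of more than $J$ leaders is at most $1/4H$. For such $x$, symmetry shows that the last term is a leader with chance at most $J/N+1/4H\le1/2H$. So the expected number of entries that win against $N$ random positions is at most $n/2H$, and with chance at least $1/2$ there are at most $n/H$ of them.

Let $\Pi$ be the union of $6H$ independent samples of size $N$. Enlarging a set of positions can only remove winners. So the expected measure of the set of $x$ at which the conclusion fails for some $b$ is at most $e^H(4He^{-4H}+2^{-6H})\le e^{-H}$. Fix a $\Pi$ that does at least this well. \qed

We call $\cD^\Pi$ the \textbf{sample} of $\cD$. Write $\Win_t(x;b,\cD)$ for the list of entries that have won for $b$ by time $t$, truncated at size $\lfloor n/H\rfloor$. This is a $(V\sm z)$-list. With probability at least $1-e^{-H}$, the truncation has no effect for any $b$.

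\subsection{The case of one maximal set}

Suppose that $S$ is the only maximal member of $\cS$. Then $\theta$ is a stopping time for $(\cG_t^S)$. The auxiliary labels will simply be $w=c_{-S}$. We sort the possible values of $c_S$ by their conditional probabilities, and take a sample from each class.

First we group the arrival times. Put $t_0=-1$, and let $t_{j+1}$ be the first $t>t_j$ with
\[\sfP(t_j<\theta\le t\,|\,\cG_t^{S\sm z})>\alpha,\]
or $\infty$ if there is none. Let $Z_t$ be the event that $t_j<\theta\le t$, where $j$ is such that $t_j\le t<t_{j+1}$. By~(\ref{eq:indep}), $\sfP(Z_t\,|\,\cG_t^{V\sm z})\le\alpha$. The events $\{t_{j-1}<\theta\le t_j<\infty\}$ are disjoint and have probability at least $\alpha\sfP(t_j<\infty)$. Hence $\sfP(t_{J+1}<\infty)\le1/K$, where $J=\lceil K/\alpha\rceil$.

For $b\in\prod_{T\ne S}A_T$, $a\in A_S$ and $j\in[J]$, let
\[E(b,a,j)=\{c_{-S}=b,\ c_S=a,\ t_{j-1}<\theta\le t_j<\infty\},\qquad E(b)=\bigcup_{a,j}E(b,a,j).\]
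Let $\pi_t(b,a,j)$ and $\pi_t(b)$ be their conditional probabilities given $\cG_t^{S\sm z}$. Put $\lambda_t(b,a,j)=\pi_t(b,a,j)/\pi_t(b)$, with $0/0=0$, and $\pi^*(b)=\max_t\pi_t(b)$. Doob's inequality gives $\sfP(\pi^*(b)\ge u)\le\sfP(E(b))/u$. Integrating and summing over $b$,
\begin{equation}\label{eq:entropy}
\sum_b\sfE\,\pi^*(b)\le\sum_b\sfP(E(b))\Big(1+\log\frac1{\sfP(E(b))}\Big)=O(K).
\end{equation}

Let $l_0=\lceil\log_2(2^KJ)\rceil\le K^C$. For $0\le l\le l_0$, say that $(a,j)$ \emph{qualifies} for $(b,l)$ at time $t$ if $t_j\le t$ and either $l=l_0$ or $\max_{t'\le t}\lambda_{t'}(b,a,j)\ge2^{-l}$. Let $\cD(b,l)$ be the $(S\sm z)$-list of qualifying pairs, truncated at size $n_l=2^l(l_0+1)K$.

Under $\sfP(\,\cdot\,|\,E(b))$ each $\lambda_t(b,a,j)$ is a martingale, and these martingales sum to $1$. By Doob's inequality, under this measure the expected number of pairs that ever qualify for $(b,l)$ is at most $2^l$. (For $l=l_0$ this is trivial.) So with probability at least $1-1/K$, if $x\in E(b)$ then none of the lists $\cD(b,l)$ is affected by its truncation.

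Apply Lemma~\ref{lem:sample} to each $\cD(b,l)$, giving $(a,j)$ the score $Y(a,b)$. Here $H=K^C$ is a large power of $K$. Let $\cE_S(b)$ consist of the first coordinates of the entries of these samples, over all $l$. For $H$ large enough, with probability at least $1-1/K$ no list of winners is affected by its truncation.

Discard the three exceptional events just described, and suppose that $t\ge\theta$ and $x\notin Z_t$. Then $x\in E(b,a,j)$ for some $(b,a,j)$ with $t_j\le t$. Let $l$ be least such that $(a,j)$ qualifies for $(b,l)$ at time $t$. Then $\lambda_{t'}(b,a,j)\le2^{1-l}$ for all $t'\le t$. So if~(\ref{eq:step}) fails, then for some $t'\ge t_j$,
\begin{equation}\label{eq:enter}
(a,j)\hbox{ arrives in }\Win(x;b,\cD(b,l))\hbox{ at time }t',\quad\hbox{and}\quad\lambda_{t'}(b,a,j)\le2^{1-l}.
\end{equation}

For fixed $b,a,j,l,t'$, the event~(\ref{eq:enter}) lies in $\cG_{t'}^{V\sm z}$, while $E(b,a,j)\cap\{t_j\le t'\}$ lies in $\cG_{t'}^S$. By~(\ref{eq:indep}), on the event~(\ref{eq:enter}) we have
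\[\sfP(E(b,a,j)\,|\,\cG_{t'}^{V\sm z})=\pi_{t'}(b,a,j)\le2^{1-l}\pi^*(b).\]
Each list of winners receives at most $n_l/H$ entries. By~(\ref{eq:entropy}), the total probability of such a failure is therefore at most
\[\sum_{b,l}\frac{n_l}H\,2^{1-l}\,\sfE\,\pi^*(b)=O\big((l_0+1)^2K^2/H\big).\]
This is at most $1/K$ for a suitable $H=K^C$, which proves Lemma~\ref{lem:step} in this case. \qed

\subsection{The case of several maximal sets}

Now suppose that $\cS$ has $p\ge2$ maximal members. Let $F$ be their intersection, so that $z\in F$. Put
\[\kappa=K^{-2(p-1)},\quad\rho=K^{-2p},\quad r=K^2/\rho,\quad J=\lceil K^2/(\alpha\rho)\rceil,\quad N=rJK.\]

The idea is to confine each maximal label $c_S$ to a small set, called a container. If $c_S$ wins against the sample of its container, then it belongs to a much smaller set, the list of winners. That list depends on the coordinates outside $S$. We freeze those coordinates at a `landmark' and use the result as a new container. Each label can move to a smaller container at most $K$ times. Finner's inequality will show that all $p$ labels seldom need to move at about the same time.

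The construction has $J$ stages. It produces $(\cG_t^{F\sm z})$-stopping times $0=t_1\le t_2\le\cdots\le t_{J+1}\le\infty$. We call $[t_j,t_{j+1}]$ the $j$th \textbf{period}. The periods are common to all maximal sets $S$. Landmarks, records and containers are defined separately for each $S$, which we usually omit from the notation.

At stage $j$ we shall fix $N$ points, the \textbf{landmarks}, in each possible cube $Q_t(x)$. Let $x^{j,n}$ be obtained from $x$ by replacing its coordinates outside $S$ with those of the $n$th landmark of $Q_{t_j}(x)$. Every $\cG^S_{t_j}$-measurable quantity has the same value at $x$ and at $x^{j,n}$.

\textbf{Records and containers.}\quad A \textbf{record} is a sequence of at most $r$ triples $(j,n,b)$. Here $j\in[J]$ is non-decreasing along the sequence, $n\in[N]$, and $b\in\prod_{T\ne S}(A_T\cup\{\bot\})$, where $\bot$ stands for a label that has not arrived. There are at most $2^{K^C}$ records. Fix an integer $H\le K^C$ such that $H\ge2r+K|\cS|$ and $e^H$ exceeds $K(K+1)$ times the number of records.

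For each record $w$ and $0\le l\le K$ we define an $(S\sm z)$-list $\cD(w,l)$ of size at most $2^{K-l}$, called a \textbf{container}. Once it is defined, we fix its sample by Lemma~\ref{lem:sample}, with $n=2^{K-l}$ and with $b$ ranging over $\prod_{T\ne S}A_T$.

For the empty record, $\cD(\emptyset,0)$ is $A_S$ from time $0$ onwards, and the other containers are empty. Now let $w$ end with $(j,n,b)$. Then $\cD(w,0)$ is empty, as are all the $\cD(w,l)$ if $b$ contains a $\bot$. Otherwise $\cD(w,l+1)$ is empty before time $t_j$, and from then on it equals
\begin{equation}\label{eq:container}
\bigcup_{w'\ \mathrm{a\ proper\ prefix\ of}\ w}\Win_{t_j}\big(x^{j,n};b,\cD(w',l)\big).
\end{equation}
This set depends only on $x_{S\sm z}$ and $Q_{t_j}(x)$, and has at most $r2^{K-l}/H\le2^{K-l-1}$ elements. These containers are defined at stage $j$, by induction on the length of $w$.

Let $\cE_S(w)$ be the union of the samples of $\cD(w',l)$ over all $l$ and all prefixes $w'$ of $w$, including $w$ itself. It has size at most $K^C$. By the choice of $H$, with probability $1-O(1/K)$ no list of winners at $x$ is affected by its truncation.

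The \textbf{level} of $x$ at $(t,w)$ is $-1$ if $c_S$ has not arrived by time $t$. Otherwise it is the largest $l$ such that $c_S\in\cD_t(w',l)$ for some prefix $w'$ of $w$. Say that $x$ is \textbf{exposed} at $(t,w)$ if $t\ge\theta$ and
\[c_S\in\Win_t\big(x;c_{-S},\cD(w',l)\big)\]
for some prefix $w'$ of $w$, where $l$ is the level. Three properties follow directly from these definitions.
\begin{itemize}
\item The level does not decrease when $t$ increases and $w$ is extended.
\item An exposed point stays exposed for as long as its level is unchanged.
\item If $t\ge\theta$, $x$ is not exposed, and no list of winners at $x$ is affected by truncation, then~(\ref{eq:step}) holds for $S$ and $w$.
\end{itemize}
Also, no point is exposed at level $K$, since the lists of winners at that level are empty.

\textbf{The construction in period $j$.}\quad We maintain a current record, which is initially empty and is $\cG_t^S$-measurable at time $t$. Let $w^-$ be the record inherited at the start of period $j$. Let $l^-$ be the level at $(t_j,w^-)$, and let $G$ be the event of being exposed there. Put
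\[G_n=\{x:\ x^{j,n}\in G\}\in\cG_{t_j}^S.\]
During the period we select some indices $n$. Let $G^*$ be the union of the $G_n$ over the indices selected so far in this period. At each time $t=t_j,t_j+1,\ldots$ we repeat the following operation for as long as possible.
\begin{quote}
If the record has fewer than $r$ terms and $\sfP(G_n\sm G^*\,|\,\cG_t^F)>\rho$ for some $n$, select such an $n$ and append $(j,n,b)$ to the record. Here $b_T$ is $c_T(x^{j,n})$ if this label has arrived by time $t_j$, and is $\bot$ otherwise.
\end{quote}
Among the eligible $n$ we take one for which $x^{j,n}_{V\sm S}$ comes first in a fixed ordering. The selected indices are $\cG_t^F$-measurable. By~(\ref{eq:container}),
\begin{equation}\label{eq:promote}
\hbox{every }x\in G^*\hbox{ has level greater than }l^-.
\end{equation}

After the selections at time $t$, call an exposed point \textbf{old} if it lies in $G$ and its level is still $l^-$, and \textbf{fresh} otherwise. Old points lie in $G\sm G^*$. Let $Z'_{j,t}\in\cG_t^F$ be the event that
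\[\sfP(\hbox{fresh at time }t'\,|\,\cG^F_{t'})>\rho\quad\hbox{for some maximal $S$ and some }t'\in[t_j,t].\]
Let $t_{j+1}$ be the first $t\ge t_j$ with $\sfP(Z'_{j,t}\,|\,\cG_t^{F\sm z})>\alpha$, or $\infty$ if there is none. The next period starts at that same time, after the selections just made. Once period $J$ has ended, the records no longer change.

\textbf{The choice of landmarks.}\quad We choose the landmarks at stage $j$ so that the following holds outside an event of probability $r/N$. After the selections at any time $t$ in period $j$, if the record has fewer than $r$ terms, then
\begin{equation}\label{eq:slice}
\sfP\big(G\sm G^*\,\big|\,\cG_t^{F\cup(V\sm S)}\big)\le\rho.
\end{equation}
To see that this is possible, choose the landmarks independently and uniformly, and let the selection procedure run to time $L$, ignoring the end of the period. The event $G$ has already been fixed. So the run depends only on $x_S$, on $Q_{t_j}(x)$, and on the set of points $x^{j,n}_{V\sm S}$.

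Given $x_S$ and $Q_{t_j}(x)$, these $N$ points and $x_{V\sm S}$ are independent and identically distributed. Run the procedure with all $N+1$ of them as landmarks. At most $r$ are selected, and deleting an unselected one does not change the run. By symmetry, adding $x_{V\sm S}$ changes the run with probability at most $r/(N+1)$. When it does not, this extra landmark is ineligible at the end of each round of selections, which is exactly~(\ref{eq:slice}). Fix a choice of landmarks that does at least as well as the average.

Over all periods and all maximal sets, (\ref{eq:slice}) therefore fails with probability at most $pJr/N=O(1/K)$.

\textbf{The records and periods are seldom exhausted.}\quad At each selection, $x$ enters $G^*$ with conditional probability greater than $\rho$. A point enters $G^*$ at most once in each period, and by~(\ref{eq:promote}) it does so in at most $K$ periods. Hence the expected length of a record is at most $K/\rho$, and it reaches $r$ with probability at most $1/K$.

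Next, for a given $S$ a point can be fresh at a given level in only one period: if it still has that level in a later period, then it is old there. So it is fresh in at most $K+1$ periods. Applying the two stopping rules in turn gives
\[\alpha\,\sfP(t_{j+1}<\infty)\le\sfP\big(t_{j+1}<\infty,\ Z'_{j,t_{j+1}}\big)\le\frac1\rho\sum_{S\ \mathrm{maximal}}\sfP(\hbox{fresh at some time in period }j).\]
Summing over $j\le J$, we obtain $\sfP(t_{J+1}<\infty)\le p(K+1)/(\alpha\rho J)=O(1/K)$.

Call $x$ \textbf{good} if $t_{J+1}=\infty$, no record reaches length $r$, (\ref{eq:slice}) always holds, and no list of winners at $x$ is affected by truncation. We have shown that $x$ is good with probability $1-O(1/K)$. From now on, the record, level and status of $x$ `at time $t$' are those after all operations at that time. They belong to the period $j$ with $t_j\le t<t_{j+1}$.

\textbf{The events $Z_t$ and the auxiliary labels.}\quad If $t_j\le t<t_{j+1}$ with $j\le J$, let $t^+=\min(t_{j+1}-1,L)$, and say that $Z_t$ occurs if $Z'_{j,t^+}$ does. For $t\ge t_{J+1}$ it does not occur. By~(\ref{eq:indep}), $\sfP(Z'_{j,u}\,|\,\cG_u^{V\sm z})\le\alpha$ whenever $t_j\le u<t_{j+1}$. The event $\{t^+=u\}$ lies in $\cG_{u+1}^{V\sm z}$, and an atom of $\cG_u^{V\sm z}$ splits into at most $2^m$ equal atoms. Summing over $u$ gives $\sfP(Z_t\,|\,\cG_t^{V\sm z})\le2^m\alpha$.

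The record for $S$ at time $t$ can be split into labels on proper subsets of $S$, as follows.
\begin{itemize}
\item Its sequence of pairs $(j,n)$ belongs to an $F$-list of size at most $r+1$.
\item If $T\not\subseteq S$, choose a maximal $S'\supseteq T$. The sequence of components $b_T$ is $\cG_t^{S\cap S'}$-measurable, so it belongs to an $(S\cap S')$-list of size at most $r+1$.
\item If $T\subsetneq S$, the sequence of components $b_T$ consists of some symbols $\bot$ followed by copies of $c_T(x)$. So it belongs to a $T$-list of size at most $(r+1)^2$.
\end{itemize}
Taking products of these lists gives the lists $\cW_{S,T}$. For tuples $w$ that do not form a record, let $\cE_S(w)$ be empty.

\textbf{Completion of the proof of Lemma~\ref{lem:step}.}\quad It remains to show that the following event has probability $O(1/K)$:
\begin{equation}\label{eq:allexposed}
\hbox{$x$ is good, and at some time $t$ with $x\notin Z_t$ it is exposed for every maximal $S$.}
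\end{equation}
Let $l_t^S$ be the level for $S$ at time $t$; it is $\cG_t^S$-measurable. Divide the times into \textbf{phases} $[\sigma_a,\sigma_{a+1})$, where $\sigma_0=0$ and $\sigma_{a+1}$ is the first $t>\sigma_a$ such that
\[\sfP(l_t^S>l^S_{\sigma_a}\,|\,\cG_t^F)>\kappa\quad\hbox{for some maximal }S.\]
Each level increases at most $K+1$ times, so the expected number of phases is at most $1+p(K+1)/\kappa$.

For a time $u$, let $\sigma$ be the start of its phase. Let $E_u$ be the union of the following events, the last two being empty if $u\ge t_{J+1}$:
\begin{itemize}
\item[(i)] $l_u^S>l_\sigma^S$ for every maximal $S$;
\item[(ii)] for some maximal $S$, $x$ is fresh at time $u$, and the conditional probability of this given $\cG_u^F$ is at most $\rho$;
\item[(iii)] for some maximal $S$, $x$ is old at time $u$, and~(\ref{eq:slice}) holds at that time.
\end{itemize}
Given $\cG_u^F$, each of (ii) and (iii) has probability at most $p\rho$. For (i) we use Finner's inequality~\cite{Fin} in the following form. If $B_1,\ldots,B_p$ are events in a product probability space, and each coordinate is involved in at most $p-1$ of them, then
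\[\sfP(B_1\cap\cdots\cap B_p)\le\prod_i\sfP(B_i)^{1/(p-1)}.\]
Each coordinate outside $F$ is omitted by some maximal set, so (i) has conditional probability at most $\kappa^{p/(p-1)}=\rho$. Thus $\sfP(E_u\,|\,\cG_u^F)\le(2p+1)\rho$. By~(\ref{eq:check}), the probability that $E_u$ occurs at the last time $u$ of some phase is $O(\rho K/\kappa)=O(1/K)$.

Now suppose that~(\ref{eq:allexposed}) holds at time $t$, and let $u\ge t$ be the last time of the phase containing $t$. We claim that $E_u$ occurs. If (i) fails, then for some maximal $S$ the level is constant throughout the phase. So $x$ is still exposed for $S$ at time $u$. If it is old, then (iii) holds because $x$ is good. If it is fresh, then $u$ belongs to the same period $j$ as $t$, since otherwise $x$ would have been exposed at the same level at the start of the period of $u$. Hence $u\le t^+$. As $x\notin Z_t$, we have $x\notin Z'_{j,u}$, so (ii) holds.

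This proves Lemma~\ref{lem:step}, and with it Proposition~\ref{prop:labels}. \qed

\section{The induction and the bootstrap}\label{sec:ind}

For our fixed $L$, let $\Lambda_d(\eps)$ be the least positive integer $\Lambda$ such that Theorem~\ref{thm:elim} holds with the size bound $K^\Lambda$, for all $K$ and all data with $|A|\le d$. Clearly $\Lambda_1=1$. There is also a trivial bound that depends on $L$ but not on $\eps$:
\begin{equation}\label{eq:trivial}
\Lambda_d(\eps)\le1+(m+1)L.
\end{equation}
Indeed, we may let $\cF'_{i,t}(x)$ be the union of the sets $\cF_{i,t'}(x')$ over all $t'\le t$ and all $x'\in Q_{t'}(x)$ that agree with $x$ outside $z$. This contains $\cF_{i,t}(x)$ and has at most $(L+1)2^{mL}K$ elements.

We must show that $\Lambda_d$ has a tame bound independent of $L$.

\subsection{An ordering on kinds}

Fix $F\subseteq U\subseteq V$. In this section all kinds $(S,T)$ satisfy $F\subseteq S\subseteq T\subsetneq U$.

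\begin{dfn}[Predecessors; avoidance]
The \textbf{predecessors} of $(S,T)$ are the kinds $(S\sm v,T)$ for $v\in S\sm F$, and the kinds $(S,T\sm v)$ for $v\in T\sm S$. Thus there is one for each $v\in T\sm F$. A kind $(S',T')$ \textbf{avoids} $(S,T)$ if either $S\not\subseteq S'$, or $S=S'$ and $T\not\subseteq T'$.
\end{dfn}

Order the kinds lexicographically by $(|S|,|T|)$, breaking ties arbitrarily. The predecessors of a kind are smaller than it, and every smaller kind avoids it.

\subsection{Tests and models}

\begin{lem}\label{lem:tests}
Let $\cR$ be a list of functions of kind $(S,T)$, where $S\ne F$. Let $\cO_1,\ldots,\cO_q$, with $q=O(1)$, be lists of functions whose kinds avoid $(S,T)$. Suppose that all have complexity at most $K$, and put $\Lambda=\Lambda_{|S\sm F|+1}(\eps/4k)$.

Then there are lists $\cH_v$ of functions, one of each predecessor kind of $(S,T)$, of complexity at most $(\Lambda K)^C$, such that with probability at least $1-1/K$,
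\[\max_{o_j\in\cO_{j,t}}\Big|\Big\langle g\prod_jo_j\Big\rangle_W\Big|\le\max_{h_v\in\cH_{v,t}}\Big|\Big\langle g\prod_vh_v\Big\rangle_W\Big|+\eps\]
for every $t$, every admissible $W$ and every $g\in\cR_t$.
\end{lem}

\textbf{Proof}\quad We make at most $2k+1$ comparisons, each with error $\eps/4k$. Let $(S_j,T_j)$ be the kind of $\cO_j$, and let $I=\{j:S_j=S\}$.

First we work with the catalogues. Let $\cV$ be the $S$-list of all products $g\prod_{j\in I}o_j$ in which the factors range over the catalogues. Assign to each $j\notin I$ an element $v\in S\sm S_j$, which necessarily lies outside $F$. For $v\in S\sm F$, let $\cV_v$ be the $(U\sm v)$-list of all products of catalogue entries over the indices $j$ assigned to $v$. An empty product is $1$. These lists have size $2^{O(K)}$.

Now remove the variables of $U\sm S$ from the lists $\cV_v$ one at a time. Suppose they are $(U'\sm v)$-lists, where $S\subsetneq U'\subseteq U$, and let $u\in U'\sm S$. Apply the definition of $\Lambda$ with $(U,A,z)$ replaced by $(U',(S\sm F)\cup\{u\},u)$, and with $\cV$ as the list that omits $u$. After at most $k$ steps we obtain $(S\sm v)$-lists $\cD_v$ of size $2^{O(K\Lambda^k)}$. Outside an event of probability $O(1/K)$, and up to the errors incurred so far, the left side of the desired inequality is at most
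\begin{equation}\label{eq:mid}
\max_{o_j\in\cO_{j,t}\ (j\in I)}\ \max_{\psi_v\in\cD_{v,t}}\ \Big|\Big\langle g\prod_{j\in I}o_j\prod_{v\in S\sm F}\psi_v\Big\rangle_W\Big|.
\end{equation}

Next we remove the variables outside $T$ from the selections. We may work with the entry $g$ in one position of $\cR$, and take unions at the end. Choose $u\in V\sm T$. For fixed $(o_j)_{j\in I}$, the inner maximum in~(\ref{eq:mid}) is a $u$-score. So Proposition~\ref{prop:labels} replaces the lists $\cO_j$, $j\in I$, by lists of kinds $(S,T_j\sm u)$.

After this replacement, the whole of~(\ref{eq:mid}) is a $u$-score. By Lemma~\ref{lem:stable}(a) and (b), we may restrict the maximum to a $(V\sm u)$-list of products, truncated at size $K^C$. As each product arrives in this list, choose a factorization of it as in~(\ref{eq:mid}) and retain the factors $\psi_v$. This replaces each $\cD_v$ by a list of size at most $K^C$ and kind $(S\sm v,V\sm u)$, with catalogue $\cD_v$. (These intermediate kinds are not required to lie inside $U$.)

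All the lists now have complexity at most $(\Lambda K)^C$. Apply Proposition~\ref{prop:labels} to them for each remaining variable of $V\sm T$. We end with lists of kinds $(S\sm v,T)$ for $v\in S\sm F$, and of kinds $(S,T_j\cap T)$ for $j\in I$, still of complexity at most $(\Lambda K)^C$. The former are the required $\cH_v$ for $v\in S\sm F$. By avoidance, each $j\in I$ can be assigned some $v\in T\sm T_j\subseteq T\sm S$. Multiplying together the lists assigned to the same $v$ gives the remaining $\cH_v$. \qed

For a finite-valued map $\gamma$, write $\sfE_W(\,\cdot\,|\,\gamma)$ for conditional expectation given $\gamma$ on the probability space $W\times\{0,1\}^{\mathbb N}$.

\begin{lem}\label{lem:model}
Let $\cA$ be a list of kind $(S,T)$, where $S\ne F$, and of complexity at most $K$. Suppose its entries are tuples $\phi=(\phi^1,\ldots,\phi^n)$ of functions, with $n\le1/\eps$. Let $\cO_1,\ldots,\cO_q$ be as in Lemma~\ref{lem:tests}, and put $\Lambda=\Lambda_{|S\sm F|+1}(\eps/32k)$.

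Then there are lists $\Gamma_v$ of maps into an alphabet of size at most $C$, one of each predecessor kind of $(S,T)$, of complexity at most $(\Lambda K)^C$, such that the following holds with probability at least $1-1/K$. For every $t$, every admissible $W$ and every $\phi\in\cA_t$ there is $\gamma\in\prod_v\Gamma_{v,t}$ with
\begin{equation}\label{eq:model}
\Big|\Big\langle\big(\phi^a-\sfE_W(\phi^a\,|\,\gamma)\big)\prod_jo_j\Big\rangle_W\Big|\le\eps\qquad\hbox{for all $a\in[n]$ and all }o_j\in\cO_{j,t}.
\end{equation}
\end{lem}

\textbf{Proof}\quad We build the lists in $\lceil16/\eps^3\rceil$ generations, starting from lists $\Gamma_v^0$ that contain one constant map. Given the lists $\Gamma_v^i$, let $\cR^i$ consist of all functions $(\phi^a-\Psi(\gamma))/2$. Here $\phi\in\cA$, $a\in[n]$, $\gamma\in\prod_v\Gamma_v^i$, and $\Psi$ is any map from the relevant product of alphabets to $[-1,1]\cap(\eps/8)\bbZ$. This list has kind $(S,T)$: a catalogue is given by the same formula, with $\phi$ and $\gamma$ ranging over their catalogues.

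Apply Lemma~\ref{lem:tests} to $\cR^i$ with error $\eps/8$. Add a constant function to each resulting list $\cH_v$, and round all values towards zero to multiples of $\eps/4k$. Let $\Gamma_v^{i+1}$ be the Cartesian product of $\Gamma_v^i$ with the rounded list. Each generation raises the complexity bound to a tame power, so the final lists have complexity at most $(\Lambda K)^C$. Their alphabets have tame size.

Fix $t$, $W$ and $\phi$. Suppose that $\gamma\in\prod_v\Gamma^i_{v,t}$ violates~(\ref{eq:model}) for some $a$, and put $g=\phi^a-\sfE_W(\phi^a\,|\,\gamma)$. Then $g$ is uniformly within $\eps/8$ of twice an entry of $\cR_t^i$. So it has correlation greater than $\eps/2$ with some product $\prod_vh_v$. Since $\av{|g|}_W\le1$, it has correlation greater than $\eps/4$ with the product of the rounded factors. Adjoining those factors to $\gamma$ increases
\[\sum_a\av{\sfE_W(\phi^a\,|\,\gamma)^2}_W\]
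by more than $\eps^2/16$. This sum lies in $[0,1/\eps]$, so~(\ref{eq:model}) is achieved in some generation. Adjoining constants extends that $\gamma$ to the final generation. \qed

\subsection{The main induction}

\begin{prop}\label{prop:boot}
Let $d\ge2$, and suppose that $\Lambda_{d-1}$ has a tame bound independent of $L$. Then, for a tame $C(\eps)$ independent of $L$,
\[\Lambda_d(\eps)\le C(\eps)\big(1+\log\Lambda_d(\eps/256k^2)\big).\]
\end{prop}

\textbf{Proof}\quad Take data as in Theorem~\ref{thm:elim} with $|A|=d$. Put $F=U\sm A$ and $\Lambda=\Lambda_d(\eps/256k^2)$. We shall construct the lists $\cF_i'$ with size at most $(\Lambda K)^C$. This suffices, because $\Lambda K\le K^{1+\log_2\Lambda}$. In each step we discard an event of probability at most $1/3K$.

\quad\textbf{Step 1: modelling the original functions.}\quad Regard $\cF_i$ as its own catalogue, so that it has kind $(U\sm i,U\sm i)$. These kinds avoid one another.

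For each $i\in A\sm z$ in turn, apply Lemma~\ref{lem:model} with error $\eps/8k$ to $\cF_i$, taking the other $d-1$ current lists as the $\cO_j$. Then replace $\cF_i$ by the $(U\sm i)$-list of all functions $\Psi(\gamma)$, where $\gamma\in\prod_v\Gamma_v$ and $\Psi$ takes values in $[-1,1]\cap(\eps/8k)\bbZ$. Each replacement costs an error of at most $\eps/4k$, and all complexities stay below $(\Lambda K)^C$. This is the only step that uses $\Lambda_d$.

To describe the outcome, call a collection $\cA=(\cA_{S,T})$ of lists of finite-valued maps, at most one of each kind, a \textbf{configuration}. Define
\[M_{t,W}(\phi_z,\cA)=\sup\Big|\Big\langle\phi_z\prod_{i\in A\sm z}\Psi_i\big((\gamma_{S,T})_{i\notin T}\big)\Big\rangle_W\Big|,\]
where the supremum is over all $\gamma_{S,T}\in\cA_{S,T,t}$ and all maps $\Psi_i$ with values in $[-1,1]$. The lists $\Gamma_v$ constructed above form a configuration $\cA$, with kinds $(U\sm\{i,v\},U\sm i)$. The left side of the inequality in Theorem~\ref{thm:elim} is at most $M_{t,W}(\phi_z,\cA)+\eps/4$. The alphabets have tame size, and every kind has $|S\sm F|\le d-2$.

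\quad\textbf{Step 2: removing $z$ from the catalogues.}\quad Suppose that some kind $(S,T)$ in the configuration has $z\in S$, and take the largest such kind. Every other kind $(S',T')$ in the configuration avoids it, because either $z\notin S'$ or $(S',T')$ is smaller. The kind of $\cF_z$ avoids it too.

Let $n$ bound the sizes of the alphabets, and put $\delta=\eps/(8\cdot3^kn^{3^k})$. Apply Lemma~\ref{lem:model}, with error $\delta$, to the tuples of indicator functions of the level sets of the entries of $\cA_{S,T}$. For the $\cO_j$ take $\cF_z$ and, for each other kind, the list of indicators of level sets of its entries. This uses only $\Lambda_{d-1}(\delta/32k)$, which is tame in $\eps$ by hypothesis. We obtain lists $\Gamma_v$ of the predecessor kinds.

Let $\xi$ be a block of $\lceil\log_2(1/\delta)\rceil$ noise bits that are not used by any entry of any list so far. Such a block exists because there are only finitely many entries, each using finitely many bits.

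Consider one of the means that define $M_{t,W}$. Write it as $\av{\phi_z\,\Psi(\gamma_0,\gamma')}_W$, where $\gamma_0=\gamma_{S,T}$, the tuple $\gamma'$ collects the other entries, and $\Psi=\prod_i\Psi_i$. Expand $\Psi$ over the at most $n^{3^k}$ values of $(\gamma_0,\gamma')$. By~(\ref{eq:model}) there is $\gamma\in\prod_v\Gamma_{v,t}$ for which we may replace each indicator $1_{\{\gamma_0=a\}}$ by
\[p_a(\gamma)=\sfE_W(1_{\{\gamma_0=a\}}\,|\,\gamma),\]
at a total cost of $n^{3^k}\delta$. Choose a map $\Phi$ such that, for each value of $\gamma$ and each $a$, the probability over $\xi$ that $\Phi(\gamma,\xi)=a$ is within $\delta$ of $p_a(\gamma)$. Since $\xi$ is independent of $\phi_z$, $\gamma$ and $\gamma'$,
\[\big|\av{\phi_z\,\Psi(\gamma_0,\gamma')}_W-\av{\phi_z\,\Psi(\Phi(\gamma,\xi),\gamma')}_W\big|\le2n^{3^k}\delta=\frac{\eps}{4\cdot3^k}.\]

Form a new configuration by deleting $\cA_{S,T}$ and adding the lists $\Gamma_v$, together with the constant list $\{\xi\}$ of kind $(F,F)$. Lists of the same kind are combined by taking Cartesian products. Every added kind $(S',T')$ has $T'\subseteq T$. So any $\Psi_i$ that was allowed to use $\gamma_0$ is now allowed to use $\gamma$ and $\xi$. Hence the old value of $M_{t,W}$ exceeds the new one by at most $\eps/(4\cdot3^k)$.

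The added kinds are smaller than $(S,T)$ and still have $|S'\sm F|\le d-2$. There are at most $3^k$ kinds, so after at most $3^k$ repetitions no kind has $z\in S$. The total error is at most $\eps/4$. The alphabets remain tame, and the complexities remain at most $(\Lambda K)^C$.

\quad\textbf{Step 3: removing $z$ from the selections.}\quad At a cost of $\eps/4$, restrict the maps $\Psi_i$ to take values in $[-1,1]\cap(\eps/4k)\bbZ$. The number of such maps is tame. Fix a position in $\cF_z$, with entry $\phi_z$. For a fixed tuple $(\gamma_{S,T})$, the maximum over these maps $\Psi_i$ is a $z$-score. So Proposition~\ref{prop:labels}, with error $\eps/4$, replaces each $\cA_{S,T}$ by a $(T\sm z)$-list of size at most $(\Lambda K)^C$. Take the union of these lists over all positions in $\cF_z$.

Finally, let $\cF_i'$ consist of all the functions $\Psi_i((\gamma_{S,T})_{i\notin T})$ formed from the new lists and the restricted maps. This is a $(U\sm\{i,z\})$-list of size at most $(\Lambda K)^C$. The total error is at most $\eps$, as required. \qed

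\textbf{Completion of the proof of Theorem~\ref{thm:elim}}\quad We show by induction on $d$ that $\Lambda_d$ has a tame bound independent of $L$. Put $\eps_j=\eps/(256k^2)^j$ and $a_j=\Lambda_d(\eps_j)$. By Proposition~\ref{prop:boot} there is $h=h(k,m)$ such that
\[a_j\le\exp^{(h)}(1/\eps_j)\,(1+\log a_{j+1})\qquad\hbox{for all }j\ge0.\]
Let $b_j=\exp^{(h+3)}(j+1/\eps+c)$. If $c=c(k)$ is large enough, then
\[\exp^{(h)}(1/\eps_j)\le b_j^{1/2}\qquad\hbox{and}\qquad1+\log b_{j+1}\le b_j^{1/2}.\]
So $a_{j+1}\le b_{j+1}$ implies $a_j\le b_j$. By~(\ref{eq:trivial}), the sequence $(a_j)$ is bounded for our fixed $L$, whereas $b_j\to\infty$. Hence $a_j\le b_j$ for all large $j$, and therefore for all $j$. In particular,
\[\Lambda_d(\eps)\le\exp^{(h+3)}(1/\eps+c).\]
This bound is tame and independent of $L$. \qed

\section{Further questions}

The most natural remaining problem in continuous time is the full pointwise form of the theorem of~\cite{Aus}.

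\begin{ques}
Do the averages $\frac1\lambda\int_0^\lambda\prod_if_i\circ\tau^{\mathbf{p}_i(t)}\,\mathrm{d}t$ converge almost everywhere for arbitrary polynomial maps $\mathbf{p}_i:\bbR\to\bbR^D$?
\end{ques}

These averages can also be written in the coordinates of Section~\ref{sec:fin}, but the windows then become arcs of the moment curve. Lemma~\ref{lem:stable} needs each window to occupy a fixed proportion of its cube. An extension to curves therefore seems to require a multilinear smoothing estimate as an additional input. Polynomial iterates in discrete time present the same difficulty, together with arithmetic ones.

A second problem is quantitative. The exponent $c$ that we obtain in Theorem~\ref{thm:fluct} is the reciprocal of an iterated exponential in $1/\eps$, because the alphabets grow in Step 2 of the proof of Proposition~\ref{prop:boot}. It would be interesting to know whether the expected number of $\eps$-fluctuations is bounded by a power of $1/\eps$. This would be a pointwise counterpart to the norm-variation estimates of~\cite{DKST,DST,vD}.

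\end{document}
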